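\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bw}{\mathbf{w}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

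\title[Noncollapsed limits of the K\"ahler-Ricci flow]{Geometric regularity of all noncollapsed limits of the K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every noncollapsed $\bF$-limit of compact K\"ahler-Ricci flows is continuous in time, for the Gromov-Hausdorff and the Gromov-$W_1$ distance. Each time slice before the final one is a singular space with singularities of codimension at least four, and its tangent cones are metric cones. The manifolds, K\"ahler classes, base points and scales are arbitrary, and no curvature bound is assumed. The main step is a volume noncollapsing theorem which needs no bound on the scalar curvature.
\end{abstract}

\maketitle
{\footnotesize \tableofcontents}

\section{Introduction}

By the work of Bamler \cite{Bam20a,Bam20b,Bam20c}, Ricci flows with a lower entropy bound subconverge to a metric flow which is smooth outside a set of parabolic codimension four. This is a statement about spacetime, and it says much less about a given time slice. It does not show that the slices converge in the Gromov-Hausdorff sense, that they depend continuously on time, or that their tangent cones are metric cones. On a single slice, the general bound for the singular set is only codimension two (cf. \cite{Bam20c,FL}).

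Hallgren, Jian, Song and Tian \cite[Theorems 1.1 and 1.2]{HJST} obtained continuity, codimension four and the cone property for one class of limits: Type I blow-ups of a fixed projective K\"ahler-Ricci flow, based at the Ricci vertices of \cite{JST}. Near these points the rescaled scalar curvature is bounded, so that the methods of \cite{Bam18,BZ} can be localized. Jian and Song \cite{JS1} have since proved a global Type I bound for the scalar curvature of every finite time solution on a compact K\"ahler manifold. This makes the theory of bounded scalar curvature available at any base point, and in \cite{JS2} they apply it to Type I limits and prove Gromov-Hausdorff convergence at the singular time. When the volume does not collapse, that convergence and a codimension four estimate for the limit are due to Li and Zhang \cite{LZ}. The estimates in these papers depend on the given flow. For limits of varying flows, much is known in the self-similar case \cite{Bam20c,HJ,HZ}.

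We show that the conclusions of \cite{HJST} hold for every noncollapsed limit of compact K\"ahler-Ricci flows. We neither assume nor prove an upper bound for the scalar curvature. We use instead that the K\"ahler forms are closed and that their second time derivative is exact.

\subsection{Statement of the main results}

Throughout, a K\"ahler-Ricci flow is a solution of $\partial_tg=-2\ric$ by K\"ahler metrics on a compact connected complex manifold of complex dimension $n\ge2$. A sequence of pointed K\"ahler-Ricci flows $(M_i,(g_{i,t})_{t\in[-T_i,0]},p_i)$, with $T_i\to T_\infty\in(0,\infty]$, is \emph{noncollapsed} if the pointed Nash entropy satisfies
\begin{equation}\label{nc}
\cN_{p_i,0}(\tau_0)\ge-Y
\end{equation}
for some $\tau_0>0$ and $Y<\infty$ independent of $i$. Along a subsequence we have
\begin{equation}\label{Fconv}
(M_i,(g_{i,t}),(\nu_{p_i,0;t}))\xrightarrow[i\to\infty]{\bF}(\cX,(\nu_t)_{t\in(-T_\infty,0]}).
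\end{equation}
We write $\cR$ and $\cS$ for the regular and singular parts of $\cX_{<0}$, and $\psi_i$ for the maps which realize the smooth convergence on $\cR$.

\begin{theorem}\label{main1}
For the limit \eqref{Fconv} of any noncollapsed sequence, the following hold.
\begin{enumerate}
\item $(\cX_t,d_t,\nu_t)$ is continuous in $t\in(-T_\infty,0]$ in the Gromov-$W_1$ sense.
\item For any continuous path $q_t\in\cR_t$, the spaces $(M_i,d_{g_{i,t}},\psi_i(q_t))$ converge to $(\cX_t,d_t,q_t)$ in the pointed Gromov-Hausdorff sense, locally uniformly in $t\in(-T_\infty,0)$. The limit is continuous in $t$ in the same sense.
\item The final slices $(M_i,d_{g_{i,0}},p_i)$ converge in the pointed Gromov-Hausdorff sense to a proper length space $(Z,d_Z,z)$. If $z_t$ is an $H_{2n}$-center of $\nu_t$, then $(\cX_t,d_t,z_t)\to(Z,d_Z,z)$ as $t\nearrow0$.
\end{enumerate}
\end{theorem}

The second theorem describes the individual slices.

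\begin{theorem}\label{main2}
For the limit \eqref{Fconv} of any noncollapsed sequence and every $t\in(-T_\infty,0)$, the following hold.
\begin{enumerate}
\item $(\cX_t,d_t,\cR_t,g_t)$ is a singular space of dimension $2n$.
\item $\dim_{\mathcal M}\cS_t\le2n-4$.
\item Every tangent cone of $(\cX_t,d_t)$ is a metric cone with vertex at the base point.
\end{enumerate}
If the flows extend to $[-T_i,\epsilon]$ for a fixed $\epsilon>0$, the same holds for the final slice $Z$.
\end{theorem}

By Perelman's monotonicity \cite{Per}, all blow-up sequences of a fixed finite time flow satisfy \eqref{nc}. The Type I sequences of \cite{HJST} extend for a definite time beyond $0$. So the two main theorems of \cite{HJST} are special cases of Theorems \ref{main1} and \ref{main2}.

Both theorems rest on the following a priori estimate, in which $r_{\Rm}$ is the curvature radius. Its first part is Perelman's no local collapsing theorem, with the curvature hypothesis replaced by the existence of the flow at later times.

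\begin{theorem}\label{main3}
For $Y<\infty$ and $\epsilon\in(0,1)$ there are $\kappa(n,Y)>0$ and $C(n,Y,\epsilon)<\infty$ with the following property. If a K\"ahler-Ricci flow is defined on $[t-2r^2,t+r^2]$ and $\cN_{x,t}(r^2)\ge-Y$, then
\begin{enumerate}
\item $|B(x,t,r)|_{g_t}\ge\kappa r^{2n}$;
\item for each $\sigma\in(0,1]$, the set $B(x,t,r)\cap\{r_{\Rm}(\cdot,t)<\sigma r\}$ is covered by at most $C\sigma^{4-2n-\epsilon}$ balls of radius $\sigma r$ for $g_t$.
\end{enumerate}
\end{theorem}

The proofs have three main ingredients. The first is an identity for the trace of a later metric with respect to an earlier one. It bounds Riemannian distances by earlier Wasserstein distances, with dimensional constants. The second is that no region can disappear before the flow ends. A disappearing region of largest entropy would be modeled on $\bR^k\times F$ with $F$ compact. The fibre $F$ has positive symplectic volume, so it defines a nonzero cohomology class, which the heat flow carries to all later times. The third is an averaging of the trace identity over almost parallel complex lines, which makes the distance comparison sharp.

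\begin{remark}
Degenerating Kummer metrics, multiplied by a flat torus, show that the bound $2n-4$ is attained. Collapsing flat tori show that Theorem \ref{main2} needs \eqref{nc}. The product of $\mathbb{CP}^1$ and a flat torus, stopped just before its singular time, shows that existence at later times is needed in Theorem \ref{main3} and in the last sentence of Theorem \ref{main2}. Our modulus of continuity comes from compactness arguments. We do not obtain the H\"older rate which is available when the scalar curvature is bounded \cite{BZ,HJST}.
\end{remark}

Section \ref{prelim} lists the results that we quote. Section \ref{dist} contains the distance estimates. We prove Theorem \ref{main3} in Section \ref{struct}, and Theorems \ref{main1} and \ref{main2} in Section \ref{limit}.

\section{Conventions and preliminary results}\label{prelim}

\subsection{Notation and conventions}

We write $\omega=g(J\cdot,\cdot)$, $\Delta$ for the Riemannian Laplacian, $R$ for the Riemannian scalar curvature, and $\Box=\partial_t-\Delta$. Thus
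\begin{gather*}
\partial_t\omega=-2\ric(\omega),\qquad \partial_t\ric(\omega)=\ddbar R,\\
2\tr_\omega\ric(\omega)=R,\qquad 2\tr_\omega\ddbar u=\Delta u .
\end{gather*}
The curvature radius $r_{\Rm}(x,t)$ is the supremum of all $r$ such that $|\Rm|\le r^{-2}$ on $B(x,t,r)$ at all times in $[t-r^2,t+r^2]$ at which the flow is defined. It is $1$-Lipschitz in $x$.

Bold letters denote points of spacetime. For $\bx=(x,t)$ and $\tau=t-s>0$, put
$$d\nu_{\bx;s}=K(\bx;\cdot,s)\,dg_s=(4\pi\tau)^{-n}e^{-f}dg_s,\qquad \cN_{\bx}(\tau)=\int f\,d\nu_{\bx;s}-n,$$
where $K$ is the heat kernel, and let $\nu_{\bx;t}=\delta_x$. We abbreviate
$$D_s(\bx,\by)=d_{W_1}^{g_s}(\nu_{\bx;s},\nu_{\by;s}).$$
Let $H=H_{2n}$ be Bamler's dimensional constant. A \emph{center} of $\bx$ at time $s$ is an $H_{2n}$-center, that is, a point $z$ with $\int d_s^2(z,\cdot)\,d\nu_{\bx;s}\le H(t-s)$.

\subsection{Entropy and heat kernel bounds}

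The following facts hold for all compact Ricci flows of real dimension $2n$.

\smallskip
\noindent\textbf{(H1)} \cite[Sections 2, 3]{Bam20a}. The function $D_s(\bx,\by)$ is nondecreasing in $s$. The variance of $\nu_{x,t;s}$ is at most $H(t-s)$, so centers exist. If $\Box u=0$, then $\Box|\nabla u|^2=-2|\nabla^2u|^2$. If the flow is defined on $[a,t]$, then $R(\cdot,t)\ge-n/(t-a)$.

\smallskip
\noindent\textbf{(H2)} \cite[Theorem 4.1]{Bam20a}. Let $\Phi(a)=\int_{-\infty}^a(4\pi)^{-1/2}e^{-b^2/4}db$. If a Borel set $E$ and its complement have positive volume, then $x\mapsto\Phi^{-1}(\nu_{x,t;s}(E))$ is $(t-s)^{-1/2}$-Lipschitz for $d_t$.

\smallskip
\noindent\textbf{(H3)} \cite[Section 5]{Bam20a}. The entropy $\cN_\bx$ is nonpositive and nonincreasing, $\int(|\nabla f|^2+R)\,d\nu\le n/\tau$, and
\begin{equation}\label{entropy}
(\tau\cN_\bx)''=-2\tau\int\Big|\ric+\nabla^2f-\frac g{2\tau}\Big|^2d\nu .
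\end{equation}
If $R\ge R_{\min}$, then $\cN_\bx'\ge R_{\min}-n/\tau$, and for $s<s'\le t_1\le t_2$ and $\bx_j=(x_j,t_j)$,
\begin{multline}\label{nashlip}
|\cN_{\bx_1}(t_1-s)-\cN_{\bx_2}(t_2-s)|\\
\le\Big(\frac n{s'-s}-R_{\min}\Big)^{1/2}D_{s'}(\bx_1,\bx_2)+n\log\frac{t_2-s}{s'-s}.
\end{multline}
So a lower entropy bound passes to bounded scales and to points at bounded $D$-distance. We often use this without comment.

\smallskip
\noindent\textbf{(H4)} \cite[Theorems 6.2, 7.1, 8.1]{Bam20a}. Let the flow be defined on $[t-2r^2,t]$. Then $|B(x,t,Ar)|\le C(n,A)r^{2n}$. If $\cN_{x,t}(r^2)\ge-Y$ and $z$ is a center of $(x,t)$ at time $t-r^2$, then
$$|B(z,t-r^2,\sqrt{2H}r)|\ge c(n,Y)r^{2n},\qquad K(x,t;\cdot,t-r^2)\le C(n,Y)r^{-2n}.$$

\noindent\textbf{(H5)} \cite[Proposition 9.5, Theorem 10.2]{Bam20a}. If $r_{\Rm}(x,t)\ge r$, then $D_{t-r^2}((x,t),(x,t-r^2))\le C(n)r$. There is $\epsilon_n>0$ such that $\cN_{x,t}(r^2)\ge-\epsilon_n$ implies $r_{\Rm}(x,t)\ge\epsilon_nr$.

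\smallskip
\noindent\textbf{(H6)} \cite[Lemma 15.27(a)]{Bam20c}; see also \cite{FL}. Given $Y,A,\theta>0$, there is $\sigma>0$ as follows. If the flow is defined on $[-\sigma^{-1},0]$, $\cN_{x,0}(1)\ge-Y$, and $z$ is a center of $(x,0)$ at time $-1$, then $|B(z,-1,A)\cap\{r_{\Rm}<\sigma\}|\le\theta$.

\begin{lemma}\label{overlap}
Suppose the times of $\bx,\by$ lie in $[a+r^2,a+Ar^2]$ and $D_{a+r^2}(\bx,\by)\le Ar$. If $\nu_{\bx;a}(E)\ge\theta>0$, then $\nu_{\by;a}(E)\ge c(n,A,\theta)>0$.
\end{lemma}

\begin{proof}
Let $u(z)=\nu_{z,a+r^2;a}(E)$, so that $\int u\,d\nu_{\bx;a+r^2}\ge\theta$. Then $u\ge\theta/2$ at a point within $C(n,A,\theta)r$ of a center of $\bx$. By (H2), $u\ge c$ on the ball of radius $\sqrt{2HA}\,r$ about a center of $\by$. This ball carries at least half of $\nu_{\by;a+r^2}$.
\end{proof}

\subsection{Metric flows and $\bF$-convergence}

A \emph{singular space} of dimension $2n$ \cite{Bam18} is a locally compact complete length space which is the completion of an open dense subset $\cR$ carrying a smooth Riemannian metric of dimension $2n$, and in which $r^{-2n}|B(x,r)\cap\cR|$ lies between positive constants for $r<1$ and $x$ in any given compact set. Minkowski dimension always refers to bounded subsets.

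For $x\in\cR_t$ and $s$ near $t$, let $x(s)\in\cR_s$ be the point on the worldline of $x$. We use the same notation for subsets. The limit \eqref{Fconv} has the following properties.

\smallskip
\noindent\textbf{(F1)} \cite[Theorems 2.4, 2.5]{Bam20c}, \cite[Section 9]{Bam20b}. The limit is an $H$-concentrated metric flow. For every $t\in(-T_\infty,0)$, the space $(\cX_t,d_t)$ is the completion of the connected manifold $(\cR_t,g_t)$, and $\nu_t(\cS_t)=0$. Under $\psi_i$, the metrics, the time vector fields and the heat kernels converge locally smoothly on $\cR$. So do the densities $K(p_i,0;\cdot)$, and their limit is the positive density of $\nu_t$. Along a subsequence, the complex structures converge to a parallel complex structure $J$.

\smallskip
\noindent\textbf{(F2)} \cite[Lemma 15.16]{Bam20c}. The functions $r_{\Rm}\circ\psi_i$ converge on $\cR$. The limit extends to a $1$-Lipschitz function on each $\cX_t$, with values in $[0,\infty]$, which vanishes exactly on $\cS_t$.

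\smallskip
\noindent\textbf{(F3)} \cite[Lemma 6.7, Theorem 9.31]{Bam20b}. Call $t$ \emph{good} if $d_{g_{i,t}}(\psi_i(x),\psi_i(y))\to d_t(x,y)$ for all $x,y\in\cR_t$. After passing to a subsequence, almost every $t$ is good.

\smallskip
We call a sequence of points $(x_i,0)$ \emph{pinched} if the flows are defined on $[-T_i,0]$ with $T_i\to\infty$, and there is $W\in\bR$ with $\cN_{x_i,0}(\tau)\to W$ for every $\tau>0$.

\smallskip
\noindent\textbf{(F4)} \cite[Theorems 2.10, 2.18]{Bam20c}. The limit based at a pinched sequence is a metric soliton whose Nash entropy is $W$. The spaces $(\cX_t,|t|^{-1/2}d_t,\cR_t)$ are all isometric to one singular space, whose singular set has Minkowski dimension at most $2n-4$.

\section{Distance estimates for the K\"ahler-Ricci flow}\label{dist}

\subsection{A trace identity}

Fix a time $b$ of a K\"ahler-Ricci flow. For $t\le b$ set
$$\Psi(x,t)=\int_t^b(b-s)R(x,s)\,ds .$$
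Since $\partial_t^2\omega=-2\ddbar R$, Taylor's formula gives
\begin{equation}\label{taylor}
\omega_b=\omega_t-2(b-t)\ric(\omega_t)-2\ddbar\Psi(\cdot,t).
\end{equation}
Taking the trace and using $\partial_t\Psi=-(b-t)R$, we get $\Box\Psi=\tr_{\omega_t}\omega_b-n$. As $\Psi(\cdot,b)=0$, integration against the conjugate heat kernel yields
\begin{equation}\label{identity}
\int_{b-\tau}^b\int\tr_{\omega_t}\omega_b\,d\nu_{x,b;t}\,dt+\int\Psi(\cdot,b-\tau)\,d\nu_{x,b;b-\tau}=n\tau .
\end{equation}
The function $\Psi$ is a version of the familiar potential $(T-t)\dot\varphi+\varphi$ used in \cite{JS1}, with the later metric itself as reference form. The idea of turning a trace bound into an energy bound for a distance function goes back to \cite{DPS,Li}.

In the next estimate the distance is measured at the later time.

\begin{proposition}\label{conc}
If the flow is defined on $[b-2\tau,b]$, then for every $x\in M$,
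$$\int d_b(x,\cdot)\,d\nu_{x,b;b-\tau}\le5n\sqrt\tau,\qquad \int|\Psi(\cdot,b-\tau)|\,d\nu_{x,b;b-\tau}\le2n\tau .$$
\end{proposition}

\begin{proof}
Write $\nu_t=\nu_{x,b;t}$ and let $\sigma\le\tau$. On $[b-\sigma,b]$ we have $R\ge-n/\sigma$, so $\Psi(\cdot,b-\sigma)\ge-n\sigma/2$. With \eqref{identity}, this gives the second estimate. The function $h=d_b(x,\cdot)$ satisfies $|\nabla h|_{g_t}^2\le\tr_{\omega_t}\omega_b$, so \eqref{identity} also gives
$$\int_{b-\sigma}^b\int|\nabla h|^2_{g_t}\,d\nu_t\,dt\le\tfrac32n\sigma .$$
Now $\frac d{dt}\int h\,d\nu_t=-\int\langle\nabla h,\nabla f\rangle\,d\nu_t$, and $\int|\nabla f|^2d\nu_t\le2n/(b-t)$ by (H3). By the Cauchy-Schwarz inequality,
$$\Big|\int h\,d\nu_{b-\sigma}-\int h\,d\nu_{b-\sigma/2}\Big|\le n\sqrt{3\sigma\log2}.$$
Sum over $\sigma=2^{-j}\tau$, $j\ge0$, and use $h(x)=0$.
\end{proof}

\subsection{Comparison of distances and of measures}

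\begin{corollary}\label{reverse}
Let the flow be defined on $[s-4r^2,s]$ and up to the times of $\bx,\by$, which lie in $[s,s+Ar^2]$. If $D_{s-r^2}(\bx,\by)\le Ar$, then $D_s(\bx,\by)\le C(n,A)r$.

In particular, there is $L=L(n)$ such that
\begin{equation}\label{linear}
d_s(x,y)\le L\ell,\qquad \ell:=D_{s-\tau}((x,s),(y,s))+\sqrt\tau,
\end{equation}
whenever the flow is defined on $[s-4\ell^2,s]$.
\end{corollary}

\begin{proof}
Replacing the points by centers, we may assume $\bx=(x,s)$ and $\by=(y,s)$. Let $E=B(x,s,20nr)$. Proposition \ref{conc} gives $\nu_{\bx;s-2r^2}(E)\ge1/2$, so $\nu_{\by;s-2r^2}(E)\ge c(n,A)$ by Lemma \ref{overlap}. Proposition \ref{conc} at $\by$ then gives $c\,d_s(y,E)\le8nr$. For \eqref{linear}, take $r=\ell$ and $A=1$.
\end{proof}

\begin{lemma}\label{abscont}
Given $Y,A,\theta>0$, there is $\delta>0$ as follows. Let the flow be defined on $[-\tau/\delta,0]$, let $\cN_{x,0}(\tau)\ge-Y$, and let $z$ be a center of $(x,0)$ at time $-\tau$. If $E\subset B(z,-\tau,A\sqrt\tau)$ and $\nu_{x,0;-\tau}(E)\le\delta$, then $|E|_{g_{-\tau}}\le\theta\tau^n$.
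\end{lemma}

\begin{proof}
Let $\tau=1$. By (H6), it suffices to show $K(x,0;q,-1)\ge c(n,A,\sigma)$ when $q\in B(z,-1,A)$ and $r_{\Rm}(q,-1)\ge\sigma$, where $\sigma<1$. Let $s$ be a small dimensional multiple of $\sigma$, let $\by=(q,-1+3s^2)$, and let $B=B(q,-1,\sigma/2)$. By (H5), $\nu_{\by;-1+s^2}(B)\ge1/2$ and $D_{-1}((x,0),\by)\le A+C$. Corollary \ref{reverse} bounds $D_{-1+2s^2}((x,0),\by)$, and Lemma \ref{overlap} gives $\nu_{x,0;-1+s^2}(B)\ge c$. The claim now follows from the parabolic Harnack inequality in the region where $|\Rm|\le\sigma^{-2}$.
\end{proof}

Suppose $T_\infty=\infty$ in \eqref{Fconv}, and let $z_i$ be centers of $(p_i,0)$ at a time $t<0$. By Lemma \ref{abscont} and (F1), for all $A,\theta>0$ and every sufficiently large compact set $\cK\subset\cR_t$,
\begin{equation}\label{volconv}
\limsup_{i\to\infty}|B(z_i,t,A)\setminus\psi_i(\cK)|\le\theta .
\end{equation}
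Only the closeness of $\nu_t(\cK)$ to $1$ is used. Hence \eqref{volconv} also holds at all times $t'$ near $t$, with the set $\cK(t')$.

\section{Structure of noncollapsed K\"ahler-Ricci flows}\label{struct}

\subsection{Symmetries of singular spaces}

The next lemma is of a standard type. We include a proof because its vector fields are not known in advance to be complete.

\begin{lemma}\label{symm}
Let $(X,d,\cR,g)$ be a singular space of dimension $2n$ whose singular set $\cS$ has Minkowski dimension at most $2n-4$.
\begin{enumerate}
\item Orthonormal parallel fields $e_1,\dots,e_k$ on $\cR$ generate an action $\phi$ of $\bR^k$ on $X$ by volume preserving isometries. If $e_a=\nabla y_a$ for all $a$, then $x\mapsto(y(x),\phi_{-y(x)}x)$ is an isometry from $X$ to $\bR^k\times y^{-1}(0)$.
\item If $\nabla V=\mathrm{Id}$ on $\cR$, then $X$ is a metric cone and $|V|$ is the distance to its vertex.
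\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nabla V=c\,\mathrm{Id}$ with $c\in\{0,1\}$. Since $|V|$ is Lipschitz, a trajectory can end in finite time only by converging to $\cS$. Let $\Omega_s\subset\cR$ be the open set where the flow $\phi$ of $V$ exists up to time $s$. The map $\phi_s:\Omega_s\to\Omega_{-s}$ multiplies $g$ by $e^{2cs}$.

Fix $s$ and work in a bounded set. The $\sigma$-neighborhood of $\cS$ has volume $O(\sigma^{7/2})$. Let $E_\sigma$ consist of the points whose trajectory meets this neighborhood by time $s$. Such a trajectory either starts in the $2\sigma$-neighborhood or spends time at least $\sigma/C$ there. By Fubini's theorem, $|E_\sigma|=O(\sigma^{5/2})$. If $x\notin E_\sigma$, then $B(x,e^{-|s|}\sigma/2)\subset\Omega_s$, because the flow stretches curves by at most $e^{|s|}$. It follows that $\cR\setminus\Omega_s$ is $\mathcal H^{2n-1}$-null. Removing a closed $\mathcal H^{2n-1}$-null set from $\cR$ does not change its length metric. So $\phi_s$ extends to a homothety of $X$, and these extensions form a group.

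For parallel fields, any composition of these isometries is a smooth local isometry on the complement in $\cR$ of a closed $\mathcal H^{2n-1}$-null set. That complement is connected, so the composition is the identity if it is the identity on a ball. The local relations between commuting flows therefore hold globally, and we obtain the action of $\bR^k$.

Suppose $e_a=\nabla y_a$. Then $y\circ\phi_v=y+v$. Put $Px=\phi_{-y(x)}x$. If $\gamma$ is a smooth curve in $\cR$ and $v$ is a smooth curve in $\bR^k$, then $\phi_vP\gamma$ is locally the image of a smooth curve in $\cR$ under an isometry. Its squared speed is $|v'|^2+|\gamma'^\perp|^2$, where $\perp$ is the component orthogonal to the $e_a$. Taking $v=y\circ\gamma$ shows that $d$ is at least the product distance. Taking $v$ affine, and $\gamma$ of constant speed and almost minimizing between points near $Px$ and $Px'$, gives the opposite inequality. This proves (1).

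In (2), $\varrho=|V|$ is $1$-Lipschitz, $V=\nabla\varrho^2/2$, and $\varrho\circ\phi_s=e^s\varrho$. The contractions $\phi_{-s}$ have a common fixed point $o$, and the backward orbit of $x$ joins it to $o$ with length $\varrho(x)$. Hence $\varrho=d(o,\cdot)$. Put $Px=\phi_{-\log\varrho(x)}x$. For $\gamma$ in $\cR\setminus\{o\}$ and a positive function $r$, the curve $\phi_{\log r}P\gamma$ has squared speed $r'^2+r^2|(P\gamma)'|^2$. Take $\gamma$ almost minimizing and develop these curves in the Euclidean plane. This shows that the comparison angle at $o$ between two orbits, measured at any pair of radii, is at most the angle measured at any other pair. So it is independent of the radii, and $X$ is a metric cone.
\end{proof}

\subsection{Limits with constant entropy}

\begin{lemma}\label{kernel}
Let $\cX$ be the limit of a noncollapsed sequence based at points $(p_i,b)$, where $b\ge0$. Let $(x_i,0)$ be a pinched sequence in the same flows, with $D_0((x_i,0),(p_i,b))$ bounded. Along a subsequence, $K(x_i,0;\cdot)\circ\psi_i$ converges smoothly on $\cR_{<0}$ to a positive function $(4\pi|t|)^{-n}e^{-f}$, which has integral one on each $\cR_t$, and
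\begin{equation}\label{soliton}
\ric+\nabla^2f=\frac g{2|t|}.
\end{equation}
\end{lemma}

\begin{proof}
The kernels are locally bounded by (H4), so they subconverge smoothly. By Lemma \ref{overlap}, sets of small $\nu_{p_i,b;t}$-measure have small $\nu_{x_i,0;t}$-measure. Hence the limit has integral one on each $\cR_t$, and it is positive by the strong maximum principle. The concave functions $\tau\cN_{x_i,0}(\tau)$ converge to a linear function, so their second derivatives tend to zero in $L^1_{\rm loc}$. Now \eqref{entropy} gives \eqref{soliton}.
\end{proof}

Consider the limit based at a pinched sequence. Its \emph{rank} $k$ is the dimension of the space of parallel vector fields on $\cR_t$. This is independent of $t$ by (F4), and it is even because $J$ is parallel (cf. \cite{HJ}). Choose an orthonormal basis $e_1,\ e_2=Je_1,\ \dots,\ e_k=Je_{k-1}$. Since $\ric(e_a)=0$, equation \eqref{soliton} gives $e_a=\nabla y_a$ with $y_a=2|t|\langle\nabla f,e_a\rangle$. By Lemma \ref{symm},
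\begin{equation}\label{product}
\cX_t=\bR^k\times F_t .
\end{equation}
The measure $e^{|y|^2/4|t|}\nu_t$ is invariant under $\bR^k$. Thus $y_*\nu_t$ has density $(4\pi|t|)^{-k/2}e^{-|y|^2/4|t|}$.

The following is a cone splitting principle in the spirit of \cite{CN,Bam20c}. Proposition \ref{conc} lets us state it for the Riemannian distance.

\begin{lemma}\label{packing}
There is $C_0=C_0(n)$ as follows. Let $0<\lambda\le1$, and let $(x_i^1,0),\dots,(x_i^N,0)$ be pinched sequences in the same flows, with $\lambda\le d_{g_{i,0}}(x_i^a,x_i^b)\le2$ for $a\ne b$. If the limit based at $(x_i^1,0)$ has rank $k$, then $N\le C_0\lambda^{-k}$.
\end{lemma}

\begin{proof}
Let $\sqrt\tau=\lambda/20n$. The balls $B(x_i^a,0,\lambda/2)$ are disjoint, and by Proposition \ref{conc} each carries at least half of $\nu_{x_i^a,0;-\tau}$. Hence
$$\int\max_aK(x_i^a,0;\cdot,-\tau)\,dg_{i,-\tau}\ge N/2 .$$
By Lemma \ref{kernel} no mass is lost, so the same holds for the limiting densities on $\cR_{-\tau}$. Let $f^a$ be their potentials. By \eqref{soliton}, $f^a-f^1$ has zero Hessian, so it is an affine function of $y$. Normalization of the mass gives
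$$f^a-f^1=\frac{|y-v_a|^2-|y|^2}{4\tau}$$
for some $v_a\in\bR^k$. If $v_a\ne0$, the set $\{y\cdot v_a>0\}$ has measures $\Phi(0)$ and $\Phi(|v_a|/\sqrt\tau)$ for the two densities. Passing (H2) to the limit gives $|v_a|\le2$. Therefore
$$\frac N2\le\int_{\bR^k}\sup_{|v|\le2}(4\pi\tau)^{-k/2}e^{-|y-v|^2/4\tau}\,dy\le C(n)\tau^{-k/2}.$$
\end{proof}

\subsection{Persistence of compact fibres}

\begin{lemma}\label{neck}
Let $(x_i,0)$ be a pinched sequence in flows which are defined up to time $1$. Let $t_0<0$ be good, and suppose that $F=F_{t_0}$ in \eqref{product} is compact. Then there are points $w_i$ such that $D_{t_0}((x_i,0),(w_i,1))$ is bounded.
\end{lemma}

\begin{proof}
Fix $o\in\cR_{t_0}$ with $|y(o)|\le1$, and put $\varrho_i=d_{g_{i,t_0}}(\psi_i(o),\cdot)$. Let $\cK_i$ be compact sets which exhaust $\cR_{t_0}$ slowly. Since $t_0$ is good, the components of $y\circ\psi_i^{-1}$ are $2$-Lipschitz on $\psi_i(\cK_i)$. Extend them to $2$-Lipschitz functions on $M_i$, forming a map $y_i:M_i\to\bR^k$. We may assume
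\begin{equation}\label{proper0}
\varrho_i\le|y_i|+\diam F+2\quad\text{on }\psi_i(\cK_i).
\end{equation}
Extend $y_i$ and $\varrho_i$ to $M_i\times[t_0,1]$ by the heat equation. Then $\varrho_i(\bw)=D_{t_0}(\bw,(\psi_i(o),t_0))$, and $\varrho_i(x_i,0)$ is bounded. So it suffices to bound $\min\varrho_i(\cdot,1)$.

We claim that there is $C_*$ such that, for any $A$ and any $t_1\in(t_0,0)$, we have for large $i$
\begin{equation}\label{proper}
\varrho_i\le|y_i|+C_*\quad\text{on }\{\varrho_i\le A+1\}\cap(M_i\times[t_1,1]).
\end{equation}
Indeed, let $\bw$ lie in this set. By (H3) and (H4), $K(\bw;\cdot,t_0)\le C(A,t_1)$. The ball of radius $\sqrt{2H(1-t_0)}$ about a center of $\bw$ at time $t_0$ carries at least half of $\nu_{\bw;t_0}$, so its volume is at least $c(A,t_1)$. By \eqref{volconv}, it contains a point of $\psi_i(\cK_i)$ when $i$ is large. The values of $y_i$ and $\varrho_i$ at that point differ from their values at $\bw$ by at most $C(n,t_0)$. Thus \eqref{proper} follows from \eqref{proper0}.

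Assume $C_*\ge\diam F+2$ and fix $A=C_*+3$. Let $\chi\ge0$ be a smooth function supported in the unit ball of $\bR^k$, with $\chi(0)>0$. Define a $k$-form on $M_i\times[t_1,1]$ by
$$\alpha_i=y_i^*(\chi\,dy_1\wedge\dots\wedge dy_k)\ \text{ on }\{\varrho_i<A\},\qquad \alpha_i=0\ \text{ elsewhere}.$$
By \eqref{proper}, $|y_i|>1$ near $\{\varrho_i=A\}$, so $\alpha_i$ is smooth and closed. (If $k=0$, this level set is empty.) Hence its restrictions $\alpha_{i,t}$ to the time slices are cohomologous.

We now show that their class is nonzero for $t_1$ close to $t_0$ and $i$ large. Put $m=n-k/2$. By our choice of basis,
$$I:=\int_{\cR_{t_0}}\chi(y)\,dy_1\wedge\dots\wedge dy_k\wedge\omega^m=m!\int_{\cR_{t_0}}\chi(y)\,dg\in(0,\infty).$$
The forms $\alpha_{i,t_1}$ are uniformly bounded, by (H1). By Corollary \ref{reverse}, they are supported within a distance of a center of $(x_i,0)$ which is bounded independently of $t_1\in(t_0,t_0/2)$. By \eqref{volconv} and the sentences after it, there is a compact set $\cK\subset\cR_{t_0}$ with two properties. It contributes at least $3I/4$ to $I$. For $t_1$ near $t_0$ and $i$ large, the complement of $\psi_i(\cK(t_1))$ contributes at most $I/4$ in absolute value to $\int\alpha_{i,t_1}\wedge\omega_{i,t_1}^m$.

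Near $\cK$, the flows and the initial values of $y_i$ converge smoothly. By local parabolic estimates, on $\psi_i(\cK(t_1))$ the map $y_i(\cdot,t_1)$ is $C^1$-close to $y$, and $\varrho_i(\cdot,t_1)$ is close to $d(o,\cdot)$, for $t_1$ near $t_0$ and $i$ large. In particular, $\varrho_i<A$ at those of its points where $\chi(y_i)\ne0$. It follows that
$$\int_{M_i}\alpha_{i,t_1}\wedge\omega_{i,t_1}^m\ge I/4 .$$
Since $\omega_{i,t_1}$ is closed, the class of $\alpha_{i,t_1}$ is nonzero. So $\alpha_{i,1}\not\equiv0$, and $\varrho_i(\cdot,1)<A$ somewhere.
\end{proof}

\subsection{Volume noncollapsing}

\begin{definition}
A point $(x,t)$ is \emph{$j$-terminal at scale $r$} if the flow is defined on $[t-2jr^2,t+jr^2]$ and
$$D_{t-jr^2}\big((x,t),(w,t+r^2/j)\big)>jr\quad\text{for all }w\in M .$$
A sequence $(x_i,0)$ is \emph{terminal} if its points are $j_i$-terminal at scale $1$, with $j_i\to\infty$.
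\end{definition}

Equivalently, by (H1), the time intervals of the flows exhaust $\bR$ and
\begin{equation}\label{terminal}
\inf_{w}D_{-\tau}((x_i,0),(w,\epsilon))\to\infty\quad\text{for all }\epsilon,\tau>0 .
\end{equation}
So a terminal sequence remains terminal after a fixed rescaling.

\begin{proposition}\label{noterminal}
For every $Y$ there is $j=j(n,Y)\ge2$ such that no point $(x,t)$ with $\cN_{x,t}(r^2)\ge-Y$ is $j$-terminal at scale $r$.
\end{proposition}

\begin{proof}
Suppose not. Then
$$W_*=\limsup_{j\to\infty}\ \sup\{\cN_{\bx}(1):\bx\text{ is $j$-terminal at scale }1\}$$
is finite, where the supremum runs over all K\"ahler-Ricci flows of dimension $n$. By rescaling, every terminal sequence satisfies $\limsup\cN_{x_i,0}(\tau)\le W_*$ for each $\tau$. Take one with $\cN_{x_i,0}(1)\to W_*$. By monotonicity, $\cN_{x_i,0}(\tau)\to W_*$ for all $\tau\le1$. Blowing up at scales which tend to zero slowly, we get a terminal sequence which is pinched with value $W_*$.

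Among all such sequences, choose $(x_i,0)$ with a limit $\cX$ of the largest rank $k$. Fix a good time $t_0<0$. By Lemma \ref{neck} and \eqref{terminal}, $F_{t_0}$ is not compact.

\begin{claim}\label{uniform}
For each $\eta>0$ there is $\tau_\eta$ such that, for every $z\in\cR_{t_0}$ and $\tau\ge\tau_\eta$,
$$W_*\le\liminf_{i}\cN_{\psi_i(z),t_0}(\tau)\le\limsup_{i}\cN_{\psi_i(z),t_0}(\tau)\le W_*+2\eta .$$
\end{claim}

\begin{proof}
For the lower bound, compare with $(x_i,0)$ by \eqref{nashlip} at arbitrarily large scales, and use monotonicity.

For the upper bound, fix $j$ such that all $j$-terminal points at scale $1$ have $\cN(1)\le W_*+\eta$. Put $\bw_0=(\psi_i(z),t_0)$. As long as $\bw_l$ is not $j$-terminal at scale $1$, we can choose $\bw_{l+1}$ at time $t_0+(l+1)/j$ with $D_{t_0-j}(\bw_l,\bw_{l+1})\le j$. For large $i$, \eqref{terminal} prevents this chain from reaching a positive time. So it stops at a $j$-terminal point $\bw_l$, with time in $[t_0,0]$ and $D_{t_0-j}(\bw_0,\bw_l)\le j^2|t_0|$. These bounds do not involve $z$. By \eqref{nashlip} and monotonicity, $\cN_{\bw_0}(\tau)\le\cN_{\bw_l}(1)+\eta$ for $\tau\ge\tau_\eta(n,j,t_0)$ and large $i$.
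\end{proof}

The proper length space $F_{t_0}$ contains a ray, so $\cX_{t_0}$ contains an isometric copy of $\bR^k\times[0,\infty)$. Hence, for small $\lambda$, there is $N\ge c(n)\lambda^{-k-1}$ with the following property. For every $\Lambda>0$ there are $z^1,\dots,z^N\in\cR_{t_0}$ whose mutual distances lie in $(\lambda\Lambda,2\Lambda)$. Fix $\lambda$ so small that $N>C_0\lambda^{-k}$.

Let $\Lambda\to\infty$. For each $\Lambda$ take $i$ large enough, move $t_0$ to time $0$, and rescale lengths by $\Lambda^{-1}$. By Claim \ref{uniform}, the points $\psi_i(z^a)$ give $N$ pinched sequences with value $W_*$. They are also terminal. Indeed, for fixed $\Lambda$ they stay at bounded $D_{t_0}$-distance from $(x_i,0)$, so \eqref{terminal} applies to them at every positive time of the original flows, and the rescaled time gap $|t_0|/\Lambda^2$ tends to zero. By maximality, the new limit has rank at most $k$. Lemma \ref{packing} gives $N\le C_0\lambda^{-k}$, a contradiction.
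\end{proof}

\begin{proposition}\label{successor}
There are $\theta(n,Y)\in(0,1)$ and $C_1(n,Y)\ge\sqrt H$ as follows. Let the flow be defined on $[t-2r^2,t+s^2]$, with $s\le\theta r$ and $\cN_{x,t}(r^2)\ge-Y$. Then there is $w\in M$ with
$$D_t\big((x,t),(w,t+s^2)\big)\le C_1s .$$
\end{proposition}

We call $(w,t+s^2)$ a \emph{successor} of $(x,t)$. Note that $t+s^2$ may be the final time of the flow.

\begin{proof}
Let $t=0$, and let $j=j(n,Y+1)$ be given by Proposition \ref{noterminal}. Choose $t_0\in(0,s^2)$ so small that $\bw_0=(x,t_0)$ satisfies $D_0((x,0),\bw_0)\le s$. Define
$$r_l^2=\min(t_l,s^2-t_l)/j,\qquad t_{l+1}=t_l+r_l^2/j .$$
Then $t_l\nearrow s^2$, and two geometric series give $\sum_ljr_l\le C(j)s$, independently of $t_0$.

We construct $\bw_l$ at time $t_l$ with $D_0(\bw_l,\bw_{l+1})\le jr_l$. Given $\bw_0,\dots,\bw_l$, we have $D_0((x,0),\bw_l)\le(1+C(j))s$. If $\theta$ is small, \eqref{nashlip} gives $\cN_{\bw_l}(r_l^2)\ge-Y-1$. The flow is defined on $[t_l-2jr_l^2,t_l+jr_l^2]$, and $\bw_l$ is not $j$-terminal at scale $r_l$. Since $t_l-jr_l^2\ge0$, this provides $\bw_{l+1}$. Any limit point of the $\bw_l$ is the required point.
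\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(1)]
Let $s$ be a small multiple of $r$, and let $\bw$ be a successor of $(x,t)$ at time $t+s^2$. A center $z$ of $\bw$ at time $t$ lies within $2C_1s$ of $x$. So $B(x,t,r)$ contains $B(z,t,\sqrt{2H}s)$, whose volume is at least $c(n,Y)s^{2n}$ by (H3) and (H4).
\end{proof}

\subsection{The codimension four estimate}

\begin{lemma}\label{onestep}
Given $Y$ and $\lambda\in(0,1)$, there is $\delta\in(0,1)$ as follows. Let the flow be defined on $[-2/\delta,1/\delta]$. Let $x^1,\dots,x^N$ have mutual $d_0$-distances in $[\lambda,2]$, and suppose that for all $a$,
$$r_{\Rm}(x^a,0)\le1,\quad\cN_{x^a,0}(1/\delta)\ge-Y,\quad\cN_{x^a,0}(\delta)-\cN_{x^a,0}(1/\delta)\le\delta .$$
Then $N\le C_0\lambda^{4-2n}$.
\end{lemma}

\begin{proof}
Otherwise let $\delta\to0$, with a fixed $N>C_0\lambda^{4-2n}$. By Lemma \ref{packing}, the limit based at $(x_i^1,0)$ has rank $k>2n-4$, hence $k\ge2n-2$. By (F4), no orbit of $\bR^k$ is contained in $\cS_t$. So every point of $\cX_t$ can be translated into $\cR_t$. Thus $F_t$ is a point or a complete smooth surface, and it is a shrinking soliton with potential $f-|y|^2/4|t|$. A complete two-dimensional shrinking soliton is compact or is the Gaussian plane (see \cite{BM}).

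If $F_t$ is a compact surface, its area is a constant multiple of $|t|$. Then balls of fixed radius in $\cX_t$ have volume $O(|t|)$. At good times near $0$, this contradicts Theorem \ref{main3}(1) and \eqref{volconv}.

Therefore $\cX$ is the Gaussian soliton, and $\cN_{x_i^1,0}(\tau)\to0$ for every $\tau$ by (F4). By (H5), $r_{\Rm}(x_i^1,0)\to\infty$, a contradiction.
\end{proof}

For a fixed flow, the cylinder is excluded in \cite{LZ} by deforming rational curves. The covering argument below is that of Cheeger and Naber \cite{CN}.

\begin{proof}[Proof of Theorem \ref{main3}(2)]
Let $t=0$ and $r=1$. All points of $B=B(x,0,1)$ have $\cN(1)\ge-Y'$, where $Y'=Y'(n,Y)$. Fix $\lambda\in(0,1)$ with $C_0\le\lambda^{-\epsilon/2}$, and take $\delta$ from Lemma \ref{onestep} for $Y'$. We may assume $\sigma=\lambda^m$.

Call $j\in\{0,\dots,m-1\}$ bad for $z\in B$ if $\lambda^{2j}>\delta$ or
$$\cN_{z,0}(\delta\lambda^{2j})-\cN_{z,0}(\lambda^{2j}/\delta)>\delta .$$
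By monotonicity, each $z$ has at most $Q=Q(n,Y,\epsilon)$ bad indices. Divide $B\cap\{r_{\Rm}<\sigma\}$ into at most $(m+1)^Q$ classes, according to the set of bad indices.

We cover one class by balls of radius $\lambda^j$, by induction on $j$. In each such ball, choose a maximal $\lambda^{j+1}$-separated subset of the class. By part (1) and (H4), it has at most $C\lambda^{-2n}$ points. If $j$ is not bad, it has at most $C_0\lambda^{4-2n}$ points, by Lemma \ref{onestep}. The total number of balls of radius $\lambda^m$ is thus at most
$$(m+1)^Q(C\lambda^{-2n})^Q(C_0\lambda^{4-2n})^m\le C(n,Y,\epsilon)\,\sigma^{4-2n-\epsilon}.$$
\end{proof}

\section{Continuity and tangent cones of the limiting flow}\label{limit}

\subsection{Convergence of time slices}

We return to \eqref{Fconv}. For $x\in\cR_t$ and $s$ near $t$, we write $x^i(s)=\psi_i(x(s))$, viewed as a point of $M_i$ or of $M_i\times\{s\}$.

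\begin{lemma}\label{slices}
Let $t_i\to t\in(-T_\infty,0)$, and suppose that
\begin{equation}\label{dconv}
d_{g_{i,t_i}}(x^i(t_i),y^i(t_i))\to d_t(x,y)\quad\text{for all }x,y\in\cR_t .
\end{equation}
Then $(M_i,d_{g_{i,t_i}},q^i(t_i))\to(\cX_t,d_t,q)$ in the pointed Gromov-Hausdorff sense for $q\in\cR_t$, and items (1) and (2) of Theorem \ref{main2} hold at time $t$. In particular, this applies with $t_i=t$ at every good time.
\end{lemma}

\begin{proof}
By (F1), a small ball about $q^i(t_i)$ carries a definite part of $\nu_{p_i,0;t_i}$. So $q^i(t_i)$ is at bounded distance from the centers of $(p_i,0)$. Thus Theorem \ref{main3} and Proposition \ref{successor} apply uniformly, at small scales, at all points $z\in B(q^i(t_i),t_i,A)$. In particular, these balls are uniformly totally bounded.

Given $\sigma>0$, let $s$ be a small multiple of $\sigma$, and let $\bw$ be a successor of $(z,t_i)$ at time $t_i+2s^2$. Then $\nu_{\bw;t_i}(B(z,t_i,\sigma))\ge1/2$. Corollary \ref{reverse} bounds $D_{t_i+s^2}(\bw,(p_i,0))$. By Lemma \ref{overlap},
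$$\nu_{p_i,0;t_i}(B(z,t_i,\sigma))\ge c>0,$$
with $c$ independent of $z$ and $i$. Choose a compact set $\cK\subset\cR_t$ with $\nu_t(\cK)>1-c$. For large $i$, every such $z$ lies within $\sigma$ of $\psi_i(\cK(t_i))$. The convergence \eqref{dconv} is uniform on $\cK$, and $\cR_t$ is dense in $\cX_t$. This proves the Gromov-Hausdorff convergence, and shows that $\cX_t$ is proper.

By (F2), the curvature radii converge under the Gromov-Hausdorff convergence to a function which vanishes exactly on $\cS_t$. So Theorem \ref{main3}(2) gives $\dim_{\mathcal M}\cS_t\le2n-4$. The upper volume bound follows from (H4) and smooth convergence. By Theorem \ref{main3} and (H4), every small ball of radius $r/2$ in our region of $M_i$ contains a point with $r_{\Rm}\ge cr$. Hence $B(x,r)\subset\cX_t$ contains a ball of radius $cr/2$ which is relatively compact in $\cR_t$. Theorem \ref{main3}(1) and smooth convergence give the lower volume bound. The other properties of a singular space are in (F1).
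\end{proof}

\subsection{Sharp distance distortion estimates}

In this subsection we write $D_s(x,y)=D_s((x,0),(y,0))$ for $x,y\in M$. We first show that if this quantity is almost constant over many scales, then it has almost reached its final value.

\begin{lemma}\label{local}
Given $Y,\epsilon>0$, there is $\eta>0$ as follows. Let the flow be defined on $[-2/\eta,0]$, with $\cN_{x,0}(1/\eta)\ge-Y$ and
$$1-\eta\le D_{-1/\eta}(x,y)\le D_{-\eta}(x,y)\le1+\eta .$$
Then $d_0(x,y)\le1+\epsilon$.
\end{lemma}

\begin{proof}
Suppose there are counterexamples $x_i,y_i$ with $\eta_i\to0$, and let $\cX$ be the limit based at $(x_i,0)$. By \eqref{nashlip}, points at bounded distance from the base points have entropy at least $-Y-1$ at each fixed scale, for large $i$. Constants $C$ below depend only on $n$ and $Y$.

\smallskip
\emph{Step 1: a parallel complex line.}
By duality there are solutions $u_i$ of the heat equation on $[-1/\eta_i,0]$ with $|\nabla u_i|\le1$, $u_i(x_i,0)=0$ and $u_i(y_i,0)\ge1-\eta_i$. They subconverge smoothly on $\cR$ to a solution $u$. A minimizing geodesic between centers of $x_i$ and $y_i$ at time $-\eta_i$ has length $1+o(1)$, and $u_i$ increases by $1-o(1)$ along it. So it contains a point $q_i$ with $|\nabla u_i|(q_i,-\eta_i)\to1$. Since $1-|\nabla u_i|^2$ is a nonnegative supersolution, its integral against $\nu_{q_i,-\eta_i;t}$ tends to zero for each $t<0$. By Lemma \ref{overlap}, the same holds for $\nu_{x_i,0;t}$. Thus $|\nabla u|=1$ on $\cR$, and (H1) gives $\nabla^2u=0$. Put $e=\nabla u$.

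Fix a good time $t=-\tau$ with $\tau<1$. By Lemmas \ref{slices} and \ref{symm}, the fields $e$ and $Je$ generate an action $\phi_\zeta$, $\zeta\in\mathbb C$, on $\cX_t$, and $\cX_t$ splits off a line with coordinate $u$. Let $a,b\in\cX_t$ be limits of centers of $x_i,y_i$. Then $d_t(a,b)\le1+C\sqrt\tau$ and $u(b)-u(a)\ge1-C\sqrt\tau$. The splitting gives
\begin{equation}\label{ab}
d_t(\phi_1a,b)\le C\tau^{1/4}.
\end{equation}

\emph{Step 2: the limit of the trace identity.}
Let $h_i=d_{g_{i,0}}(x_i,\cdot)$ and $\Psi_i=\int_t^0|s|R_{g_i}(\cdot,s)\,ds$, viewed as functions on $(M_i,g_{i,t})$. By Proposition \ref{conc} and (F1), their pullbacks are bounded in $L^1_{\rm loc}(\cR_t)$. By \eqref{taylor},
$$|\nabla h_i|^2\le\tr_{\omega_{i,t}}\omega_{i,0}=n-\tau R-\Delta\Psi_i .$$
Testing with cutoff functions bounds $\nabla h_i$ in $L^2_{\rm loc}$ and $\Delta\Psi_i$ in $L^1_{\rm loc}$. Along a subsequence, $h_i\to h$ weakly in $W^{1,2}_{\rm loc}$, $\Psi_i\to\Psi$ in $L^1_{\rm loc}$, and both converge almost everywhere. By (H1), $\Psi\ge0$.

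For any vector $v$ on $M_i$, the vectors $v$ and $Jv$ are orthogonal and of equal length for $g_{i,0}$. Therefore \eqref{taylor} gives
\begin{multline*}
(vh_i)^2+((Jv)h_i)^2\le g_{i,0}(v,v)\\
=g_{i,t}(v,v)-2\tau\ric(v,v)-\nabla^2\Psi_i(v,v)-\nabla^2\Psi_i(Jv,Jv).
\end{multline*}
Take $v=d\psi_i(e)$ and use $\ric(e)=0$. In the sense of distributions on $\cR_t$, we obtain
\begin{equation}\label{leaf}
(eh)^2+((Je)h)^2\le1-\big(e^2+(Je)^2\big)\Psi .
\end{equation}

\emph{Step 3: a Lipschitz approximation of $h$.}
With $L$ as in \eqref{linear}, define an $L$-Lipschitz function on $(M_i,g_{i,t})$ by
$$G_i(z)=\min_{w}\big\{h_i(w)+L\,D_t((z,t),(w,0))\big\}.$$
Let $z$ lie in a bounded region, and let $(w,0)$ be a successor of $(z,t)$. Applying \eqref{linear} to $w$ and a minimizer gives $|G_i(z)-h_i(w)|\le C\sqrt\tau$ for large $i$. The points $x_i,y_i$ are successors of their centers. Hence $G_i$ subconverges to an $L$-Lipschitz function $G$ on $\cX_t$ with
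\begin{equation}\label{G}
|G(a)|\le C\sqrt\tau,\qquad G(b)\ge1+\epsilon-C\sqrt\tau .
\end{equation}
Apply Proposition \ref{conc} at $(w,0)$, then Markov's inequality, and then Lemma \ref{abscont}. For each $\theta>0$ we get a constant $C_\theta$, independent of $\tau$, such that $|\Psi_i|+|h_i-G_i|^2\le C_\theta\tau$ on $B(z,t,2\sqrt\tau)$ outside a set of volume $\theta\tau^n$. By Fatou's lemma, the set
$$E=\{\Psi+|h-G|^2>C_\theta\tau\}\subset\cR_t$$
meets every ball of radius $\sqrt\tau$ in volume at most $\theta\tau^n$.

\smallskip
\emph{Step 4: restriction to an orbit.}
Let $\mathbb D\subset\mathbb C$ be the disc of radius $2$, and let $B=B(a,\sqrt\tau)\cap\cR_t$. By Theorem \ref{main3}(1) and \eqref{volconv}, $|B|\ge\tau^n/C$. The function $d_t(\cdot,\cS_t)^{-2}$ is integrable on bounded sets, and $\phi$ preserves volume. So
$$\int_{|\zeta|<3}d_t(\phi_\zeta z,\cS_t)^{-2}\,d\zeta<\infty\quad\text{for almost every }z\in B .$$
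Orbits are $1$-Lipschitz in $\zeta$, so for these $z$ we have $\phi_\zeta z\in\cR_t$ for all $\zeta\in\overline{\mathbb D}$. By Fubini's theorem, we can choose such a $z$ for which \eqref{leaf} restricts to the disc $\zeta\mapsto\phi_\zeta z$, and for which $\{\zeta\in\mathbb D:\phi_\zeta z\in E\}$ has area at most $C\theta$.

Do this for $\theta_j\to0$ and good times $-\tau_j\to0$ with $C_{\theta_j}\tau_j\to0$. We obtain functions $\hat h_j,\hat G_j,\hat\Psi_j$ on $\mathbb D$ with
$$\hat\Psi_j\ge0,\qquad|\nabla\hat h_j|^2\le1-\Delta\hat\Psi_j,$$
such that $\hat\Psi_j$ and $\hat h_j-\hat G_j$ tend to zero in measure. By \eqref{ab} and \eqref{G}, the $\hat G_j$ subconverge to a Lipschitz function $\hat G$ with $\hat G(0)=0$ and $\hat G(1)\ge1+\epsilon$.

The functions $|\zeta|^2/4-\hat\Psi_j$ are subharmonic, are bounded above, and converge in measure. Hence $\hat\Psi_j\to0$ in $L^1_{\rm loc}$. So $\limsup\int\chi|\nabla\hat h_j|^2\le\int\chi$ for every test function $\chi\ge0$. It follows that $\hat h_j\to\hat G$ weakly in $W^{1,2}_{\rm loc}$, and that $|\nabla\hat G|\le1$. This contradicts $\hat G(1)-\hat G(0)\ge1+\epsilon$.
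\end{proof}

\begin{proposition}\label{global}
Given $Y,A,\epsilon>0$, there is $\delta>0$ as follows. If the flow is defined on $[-4,0]$, $\cN_{x,0}(2)\ge-Y$ and $d_0(x,y)\le A$, then
$$d_0(x,y)-\epsilon\le D_s(x,y)\le d_0(x,y)\quad\text{for all }s\in[-\delta,0].$$
\end{proposition}

\begin{proof}
Only the first inequality needs proof, and we may assume that $\epsilon$ is small. All points used below have $\cN(1)\ge-Y'$, with $Y'=Y'(n,Y,A)$. Take $\eta\le\epsilon$ from Lemma \ref{local} and $C_1$ from Proposition \ref{successor}, both for $Y'$. Fix a small $\eta'$ with $2C_1\sqrt{\eta'}\le\eta^2$.

Consider the scales $r=\epsilon\eta(\eta\eta')^{j/2}$, for integers $0\le j\le A/(\epsilon\eta)$. Since $D_s(x,y)\in[0,A]$ is monotone, one of them satisfies
$$D_s(x,y)-D_{-r^2/\eta}(x,y)\le\epsilon\eta,\qquad s:=-\eta'r^2 .$$
Let $\gamma$ be a unit speed minimizing $g_s$-geodesic from a center of $x$ to a center of $y$. Its length $\ell$ differs from $D_s(x,y)$ by at most $r$. Put $m=\lfloor\ell/r\rfloor$, $x_0=x$ and $x_{m+1}=y$. For $1\le l\le m$, let $(x_l,0)$ be a successor of $(\gamma(lr),s)$. Then
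$$D_s(x_l,x_{l+1})\le(1+\eta^2)r,\qquad\sum_{l=0}^mD_{-r^2/\eta}(x_l,x_{l+1})\ge(m-1)r-\epsilon\eta .$$
Let $N$ be the number of $l$ with $D_{-r^2/\eta}(x_l,x_{l+1})<(1-\eta)r$. These inequalities give
$$N\eta r\le2r+\eta^2(m+1)r+\epsilon\eta,$$
and so $Nr\le C(A)\epsilon$. For these $l$, \eqref{linear} gives $d_0(x_l,x_{l+1})\le3Lr$. For the others, Lemma \ref{local} gives $d_0(x_l,x_{l+1})\le(1+\epsilon)r$. Therefore
$$d_0(x,y)\le(1+\epsilon)(m+1)r+3LNr\le D_s(x,y)+C(n,A)\epsilon .$$
Since $|s|$ is bounded below in terms of $n,Y,A,\epsilon$, the result follows from (H1).
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

\begin{proof}
We first prove \eqref{dconv} for every $t_i\to t\in(-T_\infty,0)$. It suffices to do so along a further subsequence of any subsequence, so we may use (F3). The upper limit of the left side is at most $d_t(x,y)$, because $d_t$ is the length metric of $\cR_t$.

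For the lower limit, fix $\epsilon>0$ and a good time $t'>t$ close to $t$. By (H5), the convergence of heat kernels and the variance bound, $d_{W_1}(\nu_{x(t');t},\delta_x)\le C\sqrt{t'-t}$, and likewise for $y$. Monotonicity of $W_1$-distances in $\cX$ gives
$$d_{t'}(x(t'),y(t'))\ge d_t(x,y)-C\sqrt{t'-t}.$$
Apply Proposition \ref{global}, after a fixed rescaling, with final time $t'$. Its constants are uniform for $t'$ near $t$. Together with (H5), it yields
\begin{align*}
d_{g_{i,t_i}}(x^i(t_i),y^i(t_i))&\ge D_{t_i}(x^i(t'),y^i(t'))-C\sqrt{t'-t}-o(1)\\
&\ge d_{g_{i,t'}}(x^i(t'),y^i(t'))-\epsilon-C\sqrt{t'-t}-o(1).
\end{align*}
Let $i\to\infty$, then $t'\searrow t$, and then $\epsilon\to0$. This proves \eqref{dconv}.

Lemma \ref{slices} now gives Gromov-Hausdorff convergence along every sequence $t_i\to t$. This is equivalent to locally uniform convergence to a continuous limit, so (2) holds.

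In the same way, \eqref{dconv} shows that $d_s(x(s),y(s))\to d_t(x,y)$ as $s\to t$, uniformly on each compact set $\cK\subset\cR_t$. The measures $\nu_s|_{\cK(s)}$, pulled back to $\cK$, converge to $\nu_t|_\cK$ in total variation. Since $\nu_t(\cK)$ can be taken arbitrarily close to $1$ and the variances are locally bounded, $(\cX_s,d_s,\nu_s)\to(\cX_t,d_t,\nu_t)$ in the Gromov-$W_1$ sense. At $t=0$ this holds because the variance of $\nu_s$ tends to zero. This proves (1).

For (3), fix $A$. Map each $x\in M_i$ to a center $c(x)$ of $(x,0)$ at time $-\tau$. By Proposition \ref{global}, the distortion of $c$ on $B(p_i,0,A)$ tends to zero with $\tau$, uniformly in $i$. Each $z\in B(c(p_i),-\tau,A)$ has a successor $(w,0)$, and $c(w)$ lies within $C\sqrt\tau$ of $z$. Corollary \ref{reverse} bounds $d_{g_{i,0}}(p_i,w)$. The distortion estimate on a larger ball improves this bound to $A+o(1)$ as $\tau\to0$. Hence the pointed Gromov-Hausdorff distance between $(M_i,d_{g_{i,0}},p_i)$ and $(M_i,d_{g_{i,-\tau}},c(p_i))$ tends to zero with $\tau$, uniformly in $i$.

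For fixed $\tau$, the latter spaces converge to $\cX_{-\tau}$. By (F1), all limit points of $c(p_i)$ lie within $C\sqrt\tau$ of $z_{-\tau}$. So the final slices form a Cauchy sequence, and their limit is also the limit of $(\cX_{-\tau},d_{-\tau},z_{-\tau})$ as $\tau\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

\begin{proof}
Every time is now known to be good, so (1) and (2) follow from Lemma \ref{slices}.

For (3), let $(X',d',o)$ be a pointed limit of $(\cX_t,\lambda_j^{-1}d_t,x)$, with $\lambda_j\to0$. Choose $x_i\in M_i$ converging to $x$. Along a subsequence, the monotone functions $\cN_{x_i,t}(\tau)$ converge for all small $\tau$. Their limit is bounded and monotone, so it has a limit as $\tau\to0$. For each $j$ take $i=i(j)$ large, move $t$ to time $0$, and rescale lengths by $\lambda_j^{-1}$. We obtain a pinched sequence $(x_j,0)$, in flows whose time intervals exhaust $\bR$, and their time $0$ slices converge to $(X',d',o)$.

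Let $\cX'$ be an $\bF$-limit based at successors $(w_j,1)$ of $(x_j,0)$. Time $0$ is an interior time of $\cX'$. By Theorem \ref{main1}(2) we can identify $X'$ with $\cX'_0$, which is a singular space as in Lemma \ref{symm}.

Let $f$ be the potential on $\cR'_{<0}$ given by Lemma \ref{kernel} for the points $(x_j,0)$, and write $\tau$ for minus the time. The conjugate heat equation and the trace of \eqref{soliton} give $\partial_tf=|\nabla f|^2$. Hence
$$\partial_t\nabla f=2(\nabla^2f+\ric)(\nabla f)=\tau^{-1}\nabla f .$$
So $V=2\tau\nabla f$ is constant along worldlines, and it extends smoothly to $\cR'_0$. Since $\nabla V=\mathrm{Id}-2\tau\ric$, we have $\nabla V=\mathrm{Id}$ on $\cR'_0$. By Lemma \ref{symm}(2), $X'$ is a metric cone and $|V|$ is the distance to its vertex.

It remains to see that the vertex is $o$. Fix $q\in\cR'_0$, and let $q_j=\psi_j(q)$ and $B_j=B(q_j,0,10n\sqrt\tau)$. Proposition \ref{conc} gives $\nu_{q_j,0;-\tau}(B_j)\ge1/2$. By (H2),
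$$\nu_{x_j,0;-\tau}(B_j)\ge\Phi\big(-d_{g_{j,0}}(x_j,q_j)/\sqrt\tau\big).$$
For small $\tau$ we can let $j\to\infty$. With $B=B(q,10n\sqrt\tau)$, this gives
$$\int_{B(-\tau)}(4\pi\tau)^{-n}e^{-f}dg\ge\Phi\big(-d'(o,q)/\sqrt\tau\big).$$
Integrating $\partial_tf=|V|^2/4\tau^2$ along worldlines shows that $4\tau f\to|V|^2(q)$ uniformly on $B(-\tau)$ as $\tau\to0$. Taking logarithms, we find $|V|(q)\le d'(o,q)$. Letting $q\to o$ shows that $o$ is the vertex.

Finally, suppose that the flows extend to $[-T_i,\epsilon]$. Successors of $(p_i,0)$ at a small fixed positive time form a noncollapsed sequence of base points. Time $0$ is an interior time of a subsequential limit based at them. By Theorem \ref{main1}, its slice at that time is isometric to $Z$. So (1), (2) and (3) hold for $Z$.
\end{proof}

\begin{thebibliography}{Bam20a}

\bibitem[Bam18]{Bam18} R. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018), 753--831.

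\bibitem[Bam20a]{Bam20a} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[Bam20b]{Bam20b} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023), 1121--1277. Numbering as in arXiv:2008.09298.

\bibitem[Bam20c]{Bam20c} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[BZ]{BZ} R. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature, Part II}, arXiv:1506.03154.

\bibitem[BM]{BM} J. Bernstein and T. Mettler, \emph{Two-dimensional gradient Ricci solitons revisited}, Int. Math. Res. Not. (2015), 78--98.

\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013), 321--339.

\bibitem[DPS]{DPS} J.-P. Demailly, T. Peternell and M. Schneider, \emph{K\"ahler manifolds with numerically effective Ricci class}, Compositio Math. 89 (1993), 217--240.

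\bibitem[FL]{FL} H. Fang and Yu Li, \emph{On the structure of noncollapsed Ricci flow limit spaces}, arXiv:2510.12398.

\bibitem[HJ]{HJ} M. Hallgren and W. Jian, \emph{Tangent flows of K\"ahler metric flows}, J. Reine Angew. Math. 805 (2023), 143--184.

\bibitem[HJST]{HJST} M. Hallgren, W. Jian, J. Song and G. Tian, \emph{Geometric regularity of blow-up limits of the K\"ahler-Ricci flow}, arXiv:2310.08610.

\bibitem[HZ]{HZ} M. Hallgren and J. Zhang, \emph{Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations}, arXiv:2605.25213.

\bibitem[JS1]{JS1} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620.

\bibitem[JS2]{JS2} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow II}, arXiv:2610.22941.

\bibitem[JST]{JST} W. Jian, J. Song and G. Tian, \emph{Finite time singularities of the K\"ahler-Ricci flow}, arXiv:2310.07945.

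\bibitem[Li]{Li} Yang Li, \emph{On collapsing Calabi-Yau fibrations}, J. Differential Geom. 117 (2021), 451--483.

\bibitem[LZ]{LZ} Yu Li and J. Zhang, \emph{Gromov-Hausdorff limits of noncollapsed K\"ahler-Ricci flows and the geometry of Ricci shrinkers}, arXiv:2607.25644.

\bibitem[Per]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\end{thebibliography}

\end{document}
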